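# Deterministic determinant, rank and Smith form of an integer matrix in matrix multiplication time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that computes the determinant of an integer matrix at the bit cost of one product of matrices of the same dimension and entry size, up to logarithmic factors. Storjohann reached this bound in 2005 using randomization, while all previous deterministic bounds were at least cubic in the dimension. We obtain the same deterministic bound for the rank, the Smith normal form of an arbitrary integer matrix, and the Hermite basis of a full-dimensional lattice.

## 1. Introduction

Fix $\theta\in(2,3]$ such that two $n\times n$ matrices of $b$-bit integers can be multiplied deterministically in $\tilde O(n^\theta b)$ bit operations. Here $\tilde O$ hides factors polylogarithmic in the dimensions and bit lengths. Every $\theta$ larger than the matrix multiplication exponent $\omega$ qualifies, by clearing the denominators of a bilinear algorithm over $\mathbb Q$.

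Write $\|M\|=\max|M_{ij}|$ and $\beta=\log(2+\|M\|)$. Logarithms are binary.

### Previous results

The best bounds we know of for an $n\times n$ integer matrix have the form $\tilde O(n^e\beta)$, with the following exponents $e$.

| Problem | Deterministic | Las Vegas | This paper (deterministic) |
|---|---|---|---|
| Determinant | $\omega(2)$ [R26] | $\theta$ [S05] | $\theta$ |
| Rank | $\theta+1$ (many primes) | $\theta$ [S09] | $\theta$ |
| Smith form | $\theta+1$ [S96] | $\theta$, nonsingular input [BLS20] | $\theta$, any input |
| Hermite form, nonsingular input | $\theta+1$ [SL96] | $3$ [BLS22], then $\theta$ [LS26] | $\theta$ |

Here $\omega(2)\ge3$ is the exponent for multiplying an $n\times n$ matrix by an $n\times n^2$ matrix. It is also the deterministic exponent known for testing singularity [R26] and for finding some basis of a lattice [KR25]. Exponent $\theta$ was known deterministically for testing unimodularity [PS12] and for solving a nonsingular system [BLS19].

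Reuter [R26] states as an open question whether the determinant requires randomization to reach matrix multiplication time. Birmpilis, Labahn and Storjohann [BLS21] ask for such a deterministic algorithm for the Smith form, or even for the largest invariant factor alone. They also ask for an extension to singular matrices. We settle these questions.

### New result

**Theorem 1.** Let $M\in\mathbb Z^{n\times m}$ with $n\le m$. Each of the following can be computed deterministically in $\tilde O(mn^{\theta-1}\beta)$ bit operations:

1. the determinant, if $m=n$;
2. the rank, with the lexicographically first row basis and column basis;
3. the Smith normal form;
4. the Hermite basis of the column lattice, if $M$ has rank $n$.

With the recent bound $\omega\le9/4$ (due to OpenAI; see [ABZ26]), the determinant costs $\tilde O(n^{9/4+\varepsilon}\beta)$ for every $\varepsilon>0$. Strassen's multiplication already gives a subcubic bound. Our constants are large, and we do not compute unimodular multipliers.

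### Method

We build on the key idea of the Hermite form algorithm of Birmpilis, Labahn and Storjohann [BLS22]. The group $\mathbb Z^n/A\mathbb Z^n$ is described by a *Smith massager*, whose $j$th vector is reduced modulo the $j$th invariant factor. This description is about as small as $A$. To compute with it, one cuts long entries into digits and evaluates small results modulo a number coprime to the determinant [BLS22, §10].

In [BLS22] the massager is found by a randomized algorithm. We use the same compression to construct it. Let $A$ be positive definite with $d$-bit entries, and let $\kappa$ be a large constant. Given a massager for the leading block of order $(1-1/\kappa)n$, we reduce the remaining work to an instance of dimension $O(n/\kappa)$ with entries of about $O(\kappa d)$ bits. The recurrence is essentially
$$T(n,d)\le T\big((1-1/\kappa)n,\ d\big)+T\big(cn/\kappa,\ c\kappa d\big)+\tilde O(n^\theta d).$$
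The first call saves a fraction $1/\kappa$ of $n^\theta d$. The second costs a fraction $O(\kappa^{1-\theta})$, which is smaller because $\theta>2$.

Trading dimension for precision is familiar for polynomial matrices [LNZ17]. The unbalanced split lets us lose any constant factor in that trade.

## 2. Preliminaries

A real $a\times b$ matrix $M$ has *length at most* $d$, for an integer $d$, if $(a+b)(1+\|M\|)\le2^d$. Its $r\times r$ minors are then at most $2^{rd}$ in absolute value. Sums, products and concatenations of boundedly many matrices of length $O(d)$ have length $O(d)$. We write $\{x\}$ for the entrywise fractional part.

For $N\in\mathbb Z^{n\times m}$ put $G(N)=\mathbb Z^n/N\mathbb Z^m$. Write $V\equiv_N V'$ if all columns of $V-V'$ lie in $N\mathbb Z^m$. Such a congruence may be multiplied on the right by any integer matrix.

A *chain* is a tuple $\sigma$ of positive integers with $\sigma_{j+1}\mid\sigma_j$, so the **largest comes first**. Put $Z_\sigma=\bigoplus_j\mathbb Z/\sigma_j$.

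**Definition.** Let $N\in\mathbb Z^{n\times m}$ have rank $n$. A *frame* of $N$ is a chain $\sigma=(\sigma_1,\dots,\sigma_n)$ together with $W,U\in\mathbb Z^{n\times n}$ such that:

- row $w_j$ of $W$ has entries in $[0,\sigma_j)$;
- $v\mapsto(w_jv\bmod\sigma_j)_j$ induces an isomorphism $G(N)\to Z_\sigma$;
- this isomorphism sends column $u_j$ of $U$ to the $j$th standard generator.

The $\sigma_j$ are the invariant factors of $N$. For square $N$, the matrix $W^T$ is a reduced Smith massager of $N^T$, up to column order. If $N$ has length at most $d$, then, since $|G(N)|$ divides every $n\times n$ minor,
$$\sum_j\log\sigma_j\le nd,\qquad \log\sigma_j\le nd/j. \tag{1}$$

Theorem 1 will follow from the next statement.

**Theorem 2.** Let $N\in\mathbb Z^{n\times m}$ have rank $n$ and length at most $d$. A frame of $N$ in which $U$ has length $O(d)$ can be computed deterministically in time $\tilde O(mn^{\theta-1}d)$.

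An integer constant $\kappa\ge12$, depending only on $\theta$, is fixed in §5. **Constants in $O(\cdot)$ are absolute and do not depend on $\kappa$.** Constants in $\tilde O(\cdot)$ may depend on $\theta$ and $\kappa$. All algorithms below are deterministic.

We use three known facts.

**(F1)** Integer multiplication, division and extended gcd take quasi-linear time [GG13]. Given a nonzero $b$-bit integer, a sieve and a remainder tree find an odd prime $p=O(b)$ not dividing it, in time $\tilde O(b)$. An $n\times n$ determinant modulo $p$ costs $\tilde O(n^\theta\log p)$ [BH74].

**(F2)** (Storjohann's reduction to matrix multiplication [S00, Ch. 7].) Given $q\ge2$ and an $n\times n$ matrix $A$ over $\mathbb Z/q$, one can compute invertible $P,V$ with $PAV=\operatorname{diag}(g)$, where $g$ is a chain of divisors of $q$. The time is $\tilde O(n^\theta\log q)$, and no factorization of $q$ is needed. In particular, an invertible matrix over $\mathbb Z/q$ can be inverted in this time.

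**(F3)** Let $W$ be an integer matrix of dimensions $O(n)$ whose rows have bit lengths summing to $O(nd)$. (The bit length of a row is that of its largest entry.) Let $V$ be an integer matrix with $m$ columns and length $O(d)$. Then $WV$ costs $\tilde O((n+m)n^{\theta-1}d)$. Indeed, cut the rows of $W$ into $O(n)$ rows of base-$2^d$ digits, multiply, and recombine. The transposed statement also holds.

**Lemma 3.** Let $N\in\mathbb Z^{n\times m}$ have rank $n$, length at most $\ell$, and invariant factors $\sigma$. Let $q\ge2$ with $\log q=O(\ell)$. In time $\tilde O(mn^{\theta-1}\ell)$ one can compute the numbers $g_j=\gcd(\sigma_j,q)$ and matrices $P,\bar P,V$ with entries in $[0,q)$ such that
$$P\bar P\equiv\bar PP\equiv I_n,\qquad PNV\equiv\operatorname{diag}(g)\pmod q,$$
and row $j$ of $PN$ is divisible by $g_j$.

*Proof.* Work over $\mathbb Z/q$. Apply (F2) to an $n\times2n$ matrix padded with zero rows. At most $n$ diagonal entries are nonzero. So $n$ columns of the right multiplier compress the matrix to $n$ columns with the same span.

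Absorb the columns of $N$ in this way, $n$ at a time, and multiply the transformations from last to first. This gives an $m\times n$ matrix $V_0$ such that $NV_0$ has the same column span as $N$. Apply (F2) to $NV_0$, whose cokernel is $G(N)/qG(N)$, and invert $P$. The columns of $PN$ lie in the span of $\operatorname{diag}(g)$, which gives the last assertion. ∎

## 3. Computing with a frame

The next lemma is a form of Storjohann's integrality certification [S05, BLS20]. It uses the double-plus-one lifting of Pauderis and Storjohann [PS12]. We prove the version we need.

**Lemma 4.** Let $A,V\in\mathbb Z^{n\times n}$ and $K\in\mathbb Z^{m\times n}$ have length at most $d$, and let $|\det A|\ne0$ be given. Let $t$ be a chain with $\sum_j\log t_j\le nd$. Suppose that $t_jKA^{-1}v_j$ is integral for each column $v_j$ of $V$. Then all the vectors $t_jKA^{-1}v_j\bmod t_j$ can be computed in time $\tilde O((n+m)n^{\theta-1}d)$.

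*Proof.* By splitting $K$ into row blocks, assume $m\le n$. By (F1), find a prime power $X\ge2^{2d+2}$ coprime to $\det A$, with $\log X=O(d)$. Put $h_i=2^{i+1}-1$ and
$$C_0=A^{-1}\bmod X,\qquad R_0=(I-AC_0)/X,$$
$$M_i=C_0R_i^2\bmod X,\qquad R_{i+1}=(R_i^2-AM_i)/X,$$
$$C_{i+1}=C_i+X^{h_i}C_iR_i+X^{2h_i}M_i. \tag{2}$$
These matrices are integral, and induction gives $AC_i=I-X^{h_i}R_i$.

Let $|\cdot|$ denote the maximum absolute row sum. We claim that $|C_i|\le2nX^{h_i}$. This holds for $i=0$. If it holds for $i$, then $|R_i|\le1+2n|A|\le1+2^{2d}$, and so
$$|C_{i+1}|\le2nX^{2h_i}(1+|R_i|)+nX^{2h_i+1}\le2nX^{h_{i+1}}.$$
Thus all $R_i$ and $M_i$ have length $O(d)$. We compute them for $i\le\log n+O(1)$. We do not compute the $C_i$ with $i>0$.

Take the first $i$ with $h_i\ge n$, and write $h,C,R$ for $h_i,C_i,R_i$. Since $|A^{-1}|\le2^{nd}\le X^h$, the matrix $A^{-1}R=X^{-h}(A^{-1}-C)$ has norm at most $2n+1$. Put $z_j=t_jKA^{-1}Rv_j$. Then
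$$X^hz_j=t_jKA^{-1}v_j-t_jKCv_j.$$
Both $X^hz_j$ and $(\det A)z_j$ are integral, so $z_j$ is integral. The required output is $X^hz_j\bmod t_j$.

It remains to compute the $z_j$. Treat the indices $2^b\le j<2^{b+1}$ together. For these, $z_j$ has entries of $O(nd/2^b)$ bits. It is therefore determined by
$$z_j\equiv t_jKC_iRv_j\pmod{X^{h_i}}$$
for an $i$ with $2^i=O(n/2^b)$.

By (2), a product $C_iY$ reduces to the products $R_{i-1}Y$, $M_{i-1}Y$ and $C_{i-1}[\,Y\ \ R_{i-1}Y\,]$. We start with at most $2^b$ columns. So at every level the argument has $O(n)$ columns and length $O(d\log2n)$, and the result occupies $\tilde O(n^2d)$ bits. The product by $K$ is covered by (F3). There are $O(\log 2n)$ levels and $O(\log 2n)$ values of $b$, so the total time is $\tilde O(n^\theta d)$. ∎

We now adapt the partial linearization of [BLS22, §10]. Let $A\in\mathbb Z^{n\times n}$ be nonsingular of length at most $d$. Suppose we have a frame $(\sigma,W,U)$ of $A$ with $U$ of length $O(\kappa d)$. Choose an integer $\ell\in[d,\kappa d]$ and put
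$$X=2^\ell,\qquad f_j=\max\big(1,\lceil(\log\sigma_j)/\ell\rceil\big).$$
Use the pairs $(j,i)$ with $1\le j\le n$ and $0\le i<f_j$ as indices. By (1), for every $k\le n$,
$$f_1+\dots+f_k\le k+nd/\ell. \tag{3}$$
In particular there are at most $2n$ pairs.

Let $Y$ be the matrix with columns $y_{j,i}=\{X^iA^{-1}u_j\}$, and put $J=AY$. For an integer matrix $V$, let $\operatorname{dig}(V)$ be the matrix whose row $(j,i)$ is the $i$th base-$X$ digit of $w_jV\bmod\sigma_j$.

**Lemma 5.** The matrix $J$ is integral, $\|J\|\le2^d$, and $J\operatorname{dig}(V)\equiv_AV$. In time $\tilde O(n^\theta d)$ one can compute:

- the vectors $y_{j,0}$ and the matrix $J$;
- $Y\bmod q$, for any given $q$ coprime to $\det A$ with $\log q=O(\kappa d)$;
- $\operatorname{dig}(V)$, for any given $V\in\mathbb Z^{n\times n}$ of length $O(\kappa d)$.

*Proof.* Column $(j,i)$ of $J$ is $X^iu_j-A\lfloor X^iA^{-1}u_j\rfloor$. It is integral and congruent to $X^iu_j$. Hence
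$$J\operatorname{dig}(V)\equiv_A\sum_ju_j\,(w_jV\bmod\sigma_j)\equiv_AV.$$
The bound on $J$ follows from $\|Y\|<1$.

We know $|\det A|=\prod\sigma_j$, so Lemma 4 gives the integer vectors $\sigma_jy_{j,0}$. One division per entry gives $\lfloor X^{f_j}y_{j,0}\rfloor$, whose base-$X$ digits are the vectors $\lfloor Xy_{j,i}\rfloor$. Run the recurrence $y_{j,i+1}=Xy_{j,i}-\lfloor Xy_{j,i}\rfloor$ modulo $q$. This gives $Y\bmod q$ in further time $\tilde O(n^2d)$.

Taking $q>2^{d+1}$ by (F1), we recover $J$ from $AY\bmod q$. Finally, $\operatorname{dig}(V)$ is obtained by (F3). ∎

With $\ell=d$, the matrix $J\operatorname{dig}(V)$ has length $O(d)$, with a constant independent of $V$. We call replacing $V$ by this congruent matrix *shortening $V$ modulo $A$*.

## 4. Two reductions

We start with a change of generators.

**Lemma 6.** Let $N,J,\Pi$ be integer matrices with $J\Pi\equiv_NI$, and put $N'=[\,\Pi N\ \ \ I-\Pi J\,]$. For an integer vector $y$, we have $y\equiv_{N'}0$ if and only if $Jy\equiv_N0$. The matrices $J$ and $\Pi$ induce mutually inverse isomorphisms between $G(N')$ and $G(N)$. The same holds with $\mathbb Q$ in place of $\mathbb Z$.

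*Proof.* We have $J\Pi N\equiv_N0$ and $J(I-\Pi J)=(I-J\Pi)J\equiv_N0$. Conversely, if $Jy=Nz$, then $y=\Pi Nz+(I-\Pi J)y$. So $J$ induces an injection. The matrix $\Pi$ maps the lattice of $N$ into that of $N'$, and the induced map is a right inverse of this injection. ∎

### 4.1 Removing the small invariant factors

An *$r$-compression* of $N\in\mathbb Z^{n\times m}$ consists of an integer $s\ge1$ and matrices $J_0\in\mathbb Z^{n\times r}$, $\Pi_0\in\mathbb Z^{r\times n}$ with
$$J_0\Pi_0\equiv_N sI.$$
It has length at most $\ell$ if both matrices do and $\log s\le\ell$.

**Lemma 7.** Let $N\in\mathbb Z^{n\times m}$ have rank $n$. Suppose that $N$ and a given $r$-compression, $r\le n$, have length at most $\ell$. In time $\tilde O(mn^{\theta-1}\ell)$ one can compute an integer matrix $N'$ of full row rank, with $2r$ rows, at most $3m$ columns, and length $O(\ell)$.

From a frame $(\sigma',W',U')$ of $N'$ with $U'$ of length $O(\ell)$, one can compute in the same time a frame of $N$ with $U$ of length $O(\ell)$. If $r=0$, the frame of $N$ is obtained directly.

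*Proof.* Doubling $s$ and $\Pi_0$ if necessary, assume $s\ge2$. Let $G=G(N)$, with invariant factors $\sigma$. The group $sG$ lies in an abelian group generated by $r$ elements, so it is itself generated by $r$ elements. Hence $\sigma_j\mid s$ for $j>r$.

*Splitting off a summand.* Apply Lemma 3 with $q=s^2$. For $j>r$ we have $g_j=\sigma_j$. Let $w_j$ be row $j$ of $P$, and let $v_j$ and $\bar p_j$ be column $j$ of $V$ and $\bar P$. Since $Nv_j\equiv\sigma_j\bar p_j\pmod{s^2}$, the vector
$$u_j=Nv_j/\sigma_j\qquad(j>r)$$
is integral. It satisfies $u_j\equiv\bar p_j\pmod s$ and $\sigma_ju_j\equiv_N0$.

Collect these rows $w_j$ in $W_2$ and these columns $u_j$ in $U_2$. Put $Z=\bigoplus_{j>r}\mathbb Z/\sigma_j$. Then $W_2$ induces a homomorphism $G\to Z$, and $U_2$ induces a homomorphism $Z\to G$. Their composite on $Z$ is the identity, because $W_2U_2\equiv I\pmod s$. With $N_1=[\,N\ \ U_2\,]$ we therefore have an isomorphism
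$$G\to G(N_1)\oplus Z,\qquad v\mapsto(v,W_2v). \tag{4}$$
Its inverse is $(v,z)\mapsto(I-U_2W_2)v+U_2z$. By cancellation for finite abelian groups, $G(N_1)\cong\bigoplus_{j\le r}\mathbb Z/\sigma_j$.

*Presenting the other summand.* Let $J_1$ be the first $r$ columns of $\bar P$, and $\Pi_1$ the first $r$ rows of $P$. From $\bar PP\equiv I\pmod s$ we get
$$I=J_1\Pi_1+U_2W_2+sE$$
with $E$ integral of length $O(\ell)$. Put
$$J=[\,J_1\ \ J_0\,],\qquad \Pi=\begin{pmatrix}\Pi_1\\ \Pi_0E\end{pmatrix}.$$
Then $J\Pi\equiv_{N_1}J_1\Pi_1+sE\equiv_{N_1}I$. Set $N'=[\,\Pi N_1\ \ \ I-\Pi J\,]$. It has the stated dimensions and length. By Lemma 6, $G(N')\cong G(N_1)$ is finite, so $N'$ has full row rank.

*Assembling the frame.* A frame of $N'$ has chain $(\sigma_1,\dots,\sigma_r,1,\dots,1)$. For $j\le r$ put
$$w_j=w_j'\Pi,\qquad u_j=(I-U_2W_2)Ju_j'.$$
Reduce every $w_j$, $1\le j\le n$, modulo $\sigma_j$. By (4) and Lemma 6 the result is a frame of $N$.

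The products $w_j'\Pi$ are covered by (1) and (F3). All other products have factors of length $O(\ell)$. ∎

### 4.2 Adding a thin border

The next lemma is the central step. Its matrix $\hat\Pi$ may have very long entries and is never computed.

**Lemma 8.** Let $n>\kappa$ and $k=\lceil n/\kappa\rceil$. Let
$$A=\begin{pmatrix}B&C\\C^T&F\end{pmatrix}\in\mathbb Z^{n\times n}$$
be symmetric positive semidefinite of length at most $d$, with $B$ positive definite of order $n-k$. Suppose a frame of $B$ with $U$ of length $O(d)$ is given.

Then there are integer matrices $\hat J=\operatorname{diag}(J,I_k)$ and $\hat\Pi$ with $\hat J\hat\Pi\equiv_AI$, such that the following have length $O(\kappa d)$ and can be computed in time $\tilde O(n^\theta d)$:

1. the matrix $\hat J$, and the matrix $\hat N=[\,\hat\Pi A\ \ \ I-\hat\Pi\hat J\,]$, which has between $n$ and $2n$ rows;
2. an $r$-compression $(s,J_0,\Pi_0)$ of $\hat N$ with $r\le3k$, where $J_0$ consists of columns of the identity matrix, in order, including the last $k$.

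*Proof.* Apply Lemma 5 to $B$ with $\ell=\kappa d$. This gives $J=BY$ and $\Pi=\operatorname{dig}(I)$ with $J\Pi\equiv_BI$. Hence
$$\Theta=B^{-1}(I-J\Pi)=B^{-1}-Y\Pi$$
is integral. Define
$$\hat\Pi=\begin{pmatrix}\Pi&0\\-C^T\Theta&I_k\end{pmatrix}.$$
Then
$$I-\hat J\hat\Pi=\begin{pmatrix}B\Theta&0\\C^T\Theta&0\end{pmatrix}=A\begin{pmatrix}\Theta&0\\0&0\end{pmatrix},$$
so $\hat J\hat\Pi\equiv_AI$. The number of rows of $\hat N$ follows from (3).

*Part 1.* Let $\Sigma=F-C^TB^{-1}C$. Substituting $\Theta=B^{-1}-Y\Pi$ and $B^{-1}J=Y$ gives
$$\hat\Pi A=\begin{pmatrix}\Pi B&\Pi C\\C^TY\Pi B&\ \Sigma+C^TY\Pi C\end{pmatrix},\qquad
I-\hat\Pi\hat J=\begin{pmatrix}I-\Pi J&0\\C^TY(I-\Pi J)&0\end{pmatrix}. \tag{5}$$
The inverse of $B$ now occurs only in the Schur complement $\Sigma$. Positive semidefiniteness gives $0\preceq\Sigma\preceq F$, so $\|\Sigma\|\le\|F\|$. Also $\|Y\|<1$ and $\|\Pi\|<2^{\kappa d}$. Thus the integer matrix $\hat N$ has length $O(\kappa d)$.

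The frame gives $\det B$. By (F1), choose a prime power $q$ coprime to $\det B$ that exceeds twice this bound on $\|\hat N\|$, with $\log q=O(\kappa d)$. Evaluate (5) modulo $q$, using (F2) for $B^{-1}$ and Lemma 5 for $Y$. This determines $\hat N$.

*Part 2.* Let $\sigma$ be the chain of $B$ and put $s=\sigma_{k+1}$. By (1), $\log s\le\kappa d$.

The rows of $\hat N$ are indexed by the pairs $(j,i)$, followed by $k$ border indices. *Keep* the pairs with $j\le k$ and the border indices. By (3), at most $3k$ indices are kept. Let $J_0$ consist of the corresponding unit vectors.

For $j>k$ we have $\sigma_j\mid s$. So $f_j=1$, and $a_j=sy_{j,0}$ is an integer vector with entries in $[0,s)$. Moreover
$$\hat J\begin{pmatrix}s\,e_{(j,0)}\\C^Ta_j\end{pmatrix}=\begin{pmatrix}Ba_j\\C^Ta_j\end{pmatrix}=A\begin{pmatrix}a_j\\0\end{pmatrix}.$$
By Lemma 6,
$$\begin{pmatrix}s\,e_{(j,0)}\\0\end{pmatrix}\equiv_{\hat N}\begin{pmatrix}0\\-C^Ta_j\end{pmatrix}.$$
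So $s$ times each discarded unit vector is congruent to an explicit vector of length $O(\kappa d)$ supported on kept indices. For a kept unit vector $e$, the vector $se$ is already of this form. These vectors, restricted to the kept indices, are the columns of $\Pi_0$. Computing them takes one matrix product. ∎

## 5. Proof of Theorem 2

We use two mutually recursive procedures. FRAME takes any integer matrix of full row rank. POSDEF takes a symmetric positive definite integer matrix. Each also receives a bound $d$ on the length of its input, and returns a frame with $U$ of length $O(d)$.

Let $n$ be the number of rows and $k=\lceil n/\kappa\rceil$. For $n>\kappa$ we have $k\le2n/\kappa\le n/6$.

**Base case for both procedures ($n\le\kappa$).** For input $N\in\mathbb Z^{n\times m}$, compute $A=NN^T$ and $s=\det A$ directly. Then $sI\equiv_N0$, so Lemma 7 with $r=0$ gives a frame. Replace $U$ by the congruent matrix $A\{A^{-1}U\}$, which has length $O(d)$. The time is $\tilde O(md)$.

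**FRAME$(N)$ for $n>\kappa$.**

1. Form $A=NN^T$, which has length at most $2d$, and call POSDEF$(A)$. Let $s$ be the $(k+1)$st invariant factor of $A$.
2. Apply Lemma 5 to $A$ with $\ell=2\kappa d$. Let $J_0$ consist of the columns $(j,i)$ of $J$ with $j\le k$. Let $\Pi_0$ be $s$ times the corresponding rows of $\operatorname{dig}(I)$.
3. Apply Lemma 7 to $N$ and $(s,J_0,\Pi_0)$. Call FRAME$(N')$ and assemble a frame of $N$.
4. Shorten its matrix $U$ modulo $A$, using the frame from step 1.

*Correctness.* For $j>k$ the vector $sy_{j,i}$ is integral, so $s$ times column $(j,i)$ of $J$ lies in $A\mathbb Z^n$. Hence
$$J_0\Pi_0\equiv_AsJ\operatorname{dig}(I)\equiv_AsI.$$
Since $A\mathbb Z^n\subseteq N\mathbb Z^m$, this is a compression of $N$. By (1) and (3), it has $r\le2k$ and length $O(\kappa d)$. The same inclusion shows that step 4 preserves the frame property.

**POSDEF$(A)$ for $n>\kappa$.**

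1. Call POSDEF$(B)$ on the leading block $B$ of order $n-k$, *with the same bound $d$*.
2. Apply Lemma 8 to obtain $\hat N$ and its compression.
3. Apply Lemma 7 to $\hat N$. Call FRAME$(N')$ and assemble a frame $(\sigma,\hat W,\hat U)$ of $\hat N$.
4. For $j\le n$, compute $u_j=\hat J\hat u_j$ and $w_j=\hat w_j\hat\Pi\bmod\sigma_j$.
5. Shorten $U$ modulo $A$, using the frame from step 4.

*Correctness.* By Lemma 6, $\hat J$ and $\hat\Pi$ induce inverse isomorphisms between $G(\hat N)$ and $G(A)$. So $\hat N$ has full row rank, $\sigma_j=1$ for $j>n$, and step 4 yields a frame of $A$ with $U$ of length $O(\kappa d)$.

We must compute the $w_j$ without forming $\hat\Pi$. The matrix $\hat\Pi A$ is a known block of $\hat N$. Using (F3), compute
$$c_j=\hat w_j(\hat\Pi A)/\sigma_j.$$
This row is integral, because $\hat w_j\hat N\equiv0\pmod{\sigma_j}$. It has length $O(\kappa d)$, because $\|\hat w_j\|<\sigma_j$. As $A$ is symmetric,
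$$(\hat w_j\hat\Pi)^T=\sigma_jA^{-1}c_j^T.$$
At this point $\det A=\prod\sigma_j$ is known. So Lemma 4 gives all the $w_j$ in time $\tilde O(n^\theta d)$.

**Running time.** For a call with parameters $(n,m,d)$, put
$$a=n^\theta d,\qquad b=mn^{\theta-1}d.$$
Thus $a\le b$, with equality for POSDEF. Apart from its recursive calls, each call takes time $\tilde O(b)$. Charge it $b$.

There is an absolute constant $c\ge12$ such that the recursive calls obey the following bounds.

- FRAME calls POSDEF with order $n$ and length at most $cd$.
- POSDEF calls POSDEF with order at most $(1-1/\kappa)n$ and length at most $d$.
- Each procedure calls FRAME once, with $n'\le cn/\kappa$, $m'\le cm$ and $d'\le c\kappa d$.

We take $c$ large enough to cover §6.1 as well. Now fix an integer $\kappa$ such that
$$\varepsilon:=c^4\kappa^{2-\theta}\le\frac1{4c}.$$
Then $\kappa>c$, so $n'<n$ and the recursion terminates. Since $\theta\le3$, the inner FRAME call has
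$$a'\le\varepsilon a/\kappa,\qquad b'\le\varepsilon b.$$

We claim that the total charge of a call and its descendants is at most $4\kappa a$ for POSDEF, and at most $8c\kappa a+2b$ for FRAME. Use induction on $n$, treating POSDEF first. The base cases are clear. By induction, the inner FRAME call contributes at most
$$8c\varepsilon a+2\varepsilon b\le2a+b.$$
For POSDEF the total is therefore at most
$$a+4\kappa(1-1/\kappa)a+3a=4\kappa a.$$
For FRAME it is at most
$$b+4c\kappa a+(2a+b)\le8c\kappa a+2b.$$
This proves the claim.

The total charge is thus at most a constant, depending on $\theta$, times $mn^{\theta-1}d$. Every parameter of every call is at most that call's charge, and hence at most this total. So all suppressed factors are bounded by one fixed polynomial in $\log(md)$. Theorem 2 follows. ∎

## 6. Proof of Theorem 1

The input $M$ has length $O(\beta+\log m)$.

### 6.1 Rank

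Call a row *dependent* if it lies in the rational span of the earlier rows. Equivalently, its index is the last nonzero position of some vector in the left kernel.

We find the dependent rows of a positive semidefinite $A\in\mathbb Z^{n\times n}$ of length at most $d$. For $n\le\kappa$ use elimination. Otherwise put $k=\lceil n/\kappa\rceil$.

Regard $A$ as the Gram matrix of real vectors $x_1,\dots,x_n$. Its rows satisfy exactly the same linear relations as these vectors. A recursive call on the leading block therefore finds the dependent rows among the first $n-k$.

Replace each of those rows, and the matching column, by the corresponding row and column of the identity. This replaces each redundant $x_i$ by a new unit vector orthogonal to all the others. It does not change which of the last $k$ rows are dependent. The modified matrix $A_1$ is positive semidefinite of length at most $d+1$, and its leading block $B$ is positive definite.

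Compute a frame of $B$ by Theorem 2 and apply Lemma 8 to $A_1$. Put
$$N'=[\,\Pi_0\hat N\ \ \ sI-\Pi_0J_0\,].$$
Apply Lemma 6 over $\mathbb Q$, first to $(\hat J,\hat\Pi)$ and then to $(J_0,\Pi_0/s)$. It shows that $\hat JJ_0$ induces an isomorphism from the rational cokernel of $N'$ to that of $A_1$. Dually, $y\mapsto y\hat JJ_0$ is a bijection from the left kernel of $A_1$ to that of $N'$.

This bijection preserves the last $k$ coordinates. So the last $k$ rows of $A_1$ and of $N'$ have the same pattern of dependence. A recursive call on $N'N'^T$, which has the same left kernel as $N'$, finds this pattern.

The second call has order at most $3k\le cn/\kappa$ and length at most $c\kappa d$. The other work, including the use of Theorem 2, takes time $\tilde O(a)$, where $a=n^\theta d$. By induction the total charge is at most
$$a+2\kappa(1-1/\kappa)a+2\varepsilon a\le2\kappa a.$$
As in §5, the time is $\tilde O(n^\theta d)$.

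Applying this to $MM^T$ gives the first row basis of $M$. For the column basis, scan the columns $n$ at a time. At each step apply the procedure to the Gram matrix of the independent columns found so far, followed by the new ones. This takes $O(m/n)$ calls of order at most $2n$, and proves part 2.

### 6.2 Determinant

If $M$ is singular, return $0$. Otherwise Theorem 2 gives $|\det M|=\prod\sigma_j$. By (F1), find a small odd prime $p$ not dividing this number, and compute $\det M\bmod p$. This determines the sign and proves part 1.

### 6.3 Smith form

We first record a presentation of $Z_\sigma$ with small entries. Suppose that $\sigma$ has $r$ terms, $\sum\log\sigma_j\le rd$ and $d\ge\log2r$. Put $X=2^d$.

For each base-$X$ digit position $i$ of $\sigma_j$, take a generator $e_{j,i}$ standing for $X^ie_j$. Impose the relations $Xe_{j,i}=e_{j,i+1}$ for consecutive positions. For each $j$, also impose the relation given by the digits of $\sigma_j$. This defines a square matrix $A_\sigma$ of order between $r$ and $2r$ and length $O(d)$, with $G(A_\sigma)\cong Z_\sigma$. Elements of $Z_\sigma$ are represented by their *digit vectors*, which have length $O(d)$.

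Now let $M$ have rank $r\ge1$. Let $M_1$ be a row basis, $M_2$ a column basis, and $B$ their intersection. Then $B$ is nonsingular and $M=M_2B^{-1}M_1$. Put
$$L=\{x\in\mathbb Q^{1\times r}: xM_1\text{ is integral}\}.$$
The map $x\mapsto xM_1$ identifies $L$ with the integer points in the row space of $M$. So the torsion subgroup of $G(M^T)$ is the quotient of $L$ by the rows of $M_2B^{-1}$. These rows include all the unit vectors.

Compute a frame $(\tau,W,U)$ of $M_1$. The group $L/\mathbb Z^{1\times r}$ is $\operatorname{Hom}(G(M_1),\mathbb Q/\mathbb Z)$. Hence $x\mapsto(\tau_jxu_j\bmod\tau_j)_j$ identifies it with $Z_\tau$. Compute $\det B$ by §6.2. Lemma 4, with $A=B$, $K=M_2$ and $V=U$, then gives the images of all rows of $M_2B^{-1}$.

Append their digit vectors as columns to $A_\tau$ and apply Theorem 2. The cokernel is the torsion subgroup above. Its first $r$ invariant factors are therefore the nonzero diagonal entries of the Smith form of $M$, largest first. All matrices passed to Theorem 2 have $O(n)$ rows, $O(m)$ columns and length $O(\beta+\log m)$. This proves part 3.

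### 6.4 Hermite basis

We compute the upper triangular basis $H$ of the column lattice with $0\le H_{il}<H_{ii}$ for $l>i$. The row convention follows by transposing and reversing the coordinates. The division into two subproblems follows [LS26].

Consider this auxiliary problem. We are given a chain $\sigma$ with $r\le n$ terms, generators $g_1,\dots,g_r$ of $Z_\sigma$, and $n$ target elements. Put
$$h_i=[\langle g_1,\dots,g_i\rangle:\langle g_1,\dots,g_{i-1}\rangle].$$
Every element has a unique expansion $\sum c_ig_i$ with $0\le c_i<h_i$. We want the $h_i$ and the expansions of the targets.

For $r=1$ this is division modulo $\sigma_1$. For $r>1$ put
$$D=\log|Z_\sigma|,\quad d=\lceil D/r+\log2n\rceil,\quad A=A_\sigma,\quad r'=\lfloor r/2\rfloor,\quad \Gamma=\langle g_1,\dots,g_{r'}\rangle.$$

1. **The quotient.** Append the digit vectors of $g_1,\dots,g_{r'}$ to $A$ and compute a frame, with chain $\tau$ and rows $w_j$. It identifies $Z_\sigma/\Gamma$ with $Z_\tau$, and at most $r-r'$ terms of $\tau$ exceed $1$. Map the other generators and the targets to $Z_\tau$ by (F3), and recurse. This gives $h_i$ and the coefficients $c_i$ for $i>r'$.

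2. **Subtraction.** Subtract $\sum_{i>r'}c_ig_i$ from each target, which moves it into $\Gamma$. To do so, cut the $c_i$ into base-$2^d$ digits. There are $O(r)$ digit positions in total, since $\sum\log h_i=D$. Compute the corresponding $O(r)$ elements $2^{dl}g_i$ of $Z_\sigma$, and apply (F3).

3. **The subgroup.** The pairing $(u,v)\mapsto u^TA^{-1}v\bmod1$ identifies $G(A^T)$ with the character group of $G(A)$. The characters trivial on $\Gamma$ are generated by the maps $v\mapsto w_jv/\tau_j$. They correspond to the integer vectors $(w_jA/\tau_j)^T$, which have length $O(d)$. Appending these vectors to $A^T$ therefore presents the character group of $\Gamma$. Compute a frame of that matrix, with chain $\rho$ and columns $u_j$. By duality,
$$v\mapsto\big(\rho_j\,v^TA^{-T}u_j\bmod\rho_j\big)_j$$
is an isomorphism $\Gamma\to Z_\rho$, and at most $r'$ terms of $\rho$ exceed $1$. Evaluate it by Lemma 4 on the digit vectors of $g_1,\dots,g_{r'}$ and of the new targets. Recurse to obtain the remaining $h_i$ and $c_i$.

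Apart from recursion, a call costs $\tilde O(nr^{\theta-1}d)=\tilde O(nr^{\theta-2}(D+r))$. The two subproblems split both $r$ and $D$ additively. Starting from $r=n$, there are $O(\log2n)$ levels, so the total is $\tilde O(n^{\theta-1}(D+n))$.

Finally, compute a frame of $M$ and let $g_i$ be the image of the unit vector $e_i$. By (1), $D=O(n(\beta+\log m))$. Solve the auxiliary problem once to find the $h_i$, and again with the targets $-h_ig_i$.

The expansion of $-h_ig_i$ involves only $g_1,\dots,g_{i-1}$. It gives a lattice vector
$$h_ie_i+\sum_{l<i}c_le_l,\qquad 0\le c_l<h_l.$$
These $n$ vectors have determinant $\prod h_i=|G(M)|$, so they form a basis, which is the Hermite basis. This proves part 4 and completes the proof of Theorem 1. ∎
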